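\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}

\title{On the Approximability of Low-Stretch Spanning Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the problem of finding, in a given graph, a spanning tree of minimum average stretch. We first prove that it is NP-hard to approximate within $\Omega(\log n)$, even in simple unweighted graphs. More precisely, graphs having a spanning tree of average stretch at most $6$ cannot be told apart in polynomial time from graphs in which every spanning tree has average stretch $\Omega(\log n)$, unless $P=NP$. This excludes the constant-factor approximation asked for by Elkin, Emek, Spielman and Teng (2005), and it matches the $O(\log n)$ upper bound of Hajiaghayi (2026). Under ETH, a logarithmic lower bound also holds for algorithms running in time $2^{n^{1-\varepsilon}}$. We then obtain the same $\Theta(\log n)$ threshold for the minimum fundamental cycle basis problem and for Hu's optimum communication spanning tree problem (1974), for which only approximation schemes had been ruled out. Finally, we show that the latter problem remains hard within $\Omega(\log n)$ on planar networks of treewidth three, with unit lengths and $0$--$1$ requirements.
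\end{abstract}

\maketitle

\section{Introduction}

Many networks are operated on a spanning tree, because a tree has no loops and leaves no routing decision to be made. The price is that the traffic between two neighboring nodes may have to make a long detour. Trees that keep these detours short on average are also a basic algorithmic tool, for example in online algorithms~\cite{AKPW} and in fast solvers for Laplacian systems~\cite{ST}.

The worst case over all graphs is now well understood. A designer, however, works with one particular network, which may have a much better tree than the worst-case bound promises. This paper asks whether such a tree can be found when it exists.

Let $G=(V(G),E(G))$ be a connected undirected graph with $n$ vertices, and let $d_G$ denote its distance function. Unless stated otherwise, edges have length one, and logarithms are in base two. Given a spanning tree $T$, the \emph{stretch} of an edge $e=uv$ is $d_T(e)=d_T(u,v)$. We put
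\[
\str(T)=\sum_{e\in E(G)}d_T(e),
\qquad
\avg(G)=\min_T \frac{\str(T)}{|E(G)|}.
\]
The \emph{minimum average stretch} problem asks for a tree attaining $\avg(G)$.

Two older problems are closely related. In the \emph{minimum fundamental cycle basis} problem~\cite{DPK}, we minimize the total length of the cycles that the non-tree edges close with $T$. In the \emph{optimum communication spanning tree} problem~\cite{Hu}, edges have arbitrary positive lengths, each pair of vertices has a requirement $r_{uv}\ge 0$, and we minimize $\sum_{\{u,v\}} r_{uv}\,d_T(u,v)$.

The best general approximation guarantees for these problems compare the tree with a trivial lower bound, such as $\str(T)\ge |E(G)|$. Such a comparison cannot give a ratio below $\Omega(\log n)$~\cite{AKPW}. Elkin, Emek, Spielman and Teng~\cite{EEST} asked whether the minimum average stretch can be approximated within $O(\log n)$, or even within a constant. We show that the logarithm cannot be avoided by any polynomial-time method, unless $P=NP$.

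\subsection{Our contributions}

\begin{itemize}
\item We prove that it is NP-hard to distinguish $\avg(G)\le 6$ from $\avg(G)\ge c\log n$, for a constant $c>0$. The graphs are simple, unweighted and sparse (Theorem~\ref{thm:main}). To our knowledge, no superconstant lower bound was known.

\item Under ETH, for every $\varepsilon>0$, an $\Omega(\log n)$ lower bound holds even for algorithms running in time $2^{n^{1-\varepsilon}}$ (Theorem~\ref{thm:eth}).

\item We deduce that fundamental cycle bases and communication spanning trees are NP-hard to approximate within $\Omega(\log n)$. Together with the upper bound of~\cite{Haj}, this determines the approximability of all three problems up to a constant factor (Section~\ref{sec:other}).

\item For communication spanning trees, the lower bound holds on planar networks of treewidth at most three, with unit lengths and $0$--$1$ requirements. It holds even when some spanning tree routes every requirement along a shortest path (Theorem~\ref{thm:planar}).
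\end{itemize}

\subsection{Related work}

Let us begin with upper bounds. Alon, Karp, Peleg and West~\cite{AKPW} proved that $\avg(G)\le\exp(O(\sqrt{\log n\log\log n}))$. They observed that graphs of large girth force $\Omega(\log n)$, as do grids. The upper bound was lowered to $O(\log^2 n\log\log n)$ in~\cite{EEST}, improved again in~\cite{ABN}, and brought to $O(\log n\log\log n)$ by Abraham and Neiman~\cite{AN}. A recent preprint of Hajiaghayi~\cite{Haj} reaches $O(\log n)$. The communication problem is easier in some special cases. It is polynomial on complete graphs with unit lengths~\cite{Hu}, and it has an approximation scheme when all requirements are equal~\cite{Wu}.

Much less was known about lower bounds. NP-hardness was proved in~\cite{JLR} for communication trees and in~\cite{DPK} for fundamental cycle bases. The strongest results that we know of are APX-hardness, due to Reshef~\cite{Res} for the first problem and to Galbiati, Rizzi and Amaldi~\cite{GRA} for the second. Minimizing the \emph{maximum} stretch is a different problem~\cite{CC,EP}, which we do not consider.

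Our method comes from the work of Al-Najjar, Ben-Ameur and Leguay~\cite{ABL} on robust network design. They encode a Gap-3-SAT instance in a two-terminal network and substitute copies of this network for edges. Each level of substitution adds a constant to the gap. Since their formula appears at every level, $\gamma$ levels have size $m^{\Theta(\gamma)}$ for $m$ clauses, which gives $\Omega(\log n/\log\log n)$ under ETH. We use the same kind of amplification, but we put the formula only at the last level, inside a host graph that does not depend on it. The size then stays polynomial, and we obtain the full logarithm under $P\ne NP$. Recursive substitution was also used for the hardness of sparsest cut in~\cite{GTW}.

Two other ingredients are borrowed. Our host graphs are the classical bad examples for tree embeddings, namely graphs of large girth~\cite{AKPW} and diamond graphs~\cite{GNRS}. Reading a truth assignment from a partition into two connected parts is the standard way to prove hardness of the disjoint connected subgraphs problem~\cite{HPW}. The new part is a gadget that can be cut almost for free when the formula is satisfiable, and not otherwise, although each of its requirements is an edge that the tree may use.

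\section{From Gap-3-SAT to minimum average stretch}
\label{sec:main}

Our main result is the following.

\begin{theorem}
\label{thm:main}
There is a constant $c>0$ for which it is NP-hard to distinguish between $\avg(G)\le 6$ and $\avg(G)\ge c\log n$, where $G$ is a simple connected unweighted graph with $n$ vertices and at most $3n$ edges. Hence, unless $P=NP$, minimum average stretch has no polynomial-time approximation within $k\log n$ for any $k<c/6$.
\end{theorem}

For a formula $\varphi$ with at most three literals per clause, let $\val(\varphi)$ be the largest fraction of its clauses satisfied by one assignment. By the PCP theorem~\cite{ALMSS}, there is a constant $\rho<1$ such that distinguishing $\val(\varphi)=1$ from $\val(\varphi)<\rho$ is NP-hard. This is the Gap-3-SAT problem.

A formula is \emph{monotone} if each clause is \emph{positive} (no variable is negated) or \emph{negative} (all variables are negated). Consider a mixed clause $P\vee N$, with positive part $P$ and negative part $N$. We replace it by the two clauses $P\vee z$ and $N\vee\lnot z$, where $z$ is a new variable. Satisfiability is preserved, and the number of clauses at most doubles. An assignment that falsifies the old clause falsifies one of the two new ones. So, with $\delta=(1-\rho)/2$, it is NP-hard to distinguish $\val(\varphi)=1$ from $\val(\varphi)\le 1-\delta$ for monotone formulas with at most three literals per clause.

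Theorem~\ref{thm:main} is a consequence of the next lemma.

\begin{lemma}
\label{lem:main}
Let $\varphi$ be such a monotone formula with $m$ clauses, and let $g\ge3$ be an integer. In time polynomial in $m$ and $5^g$, one can build a simple connected graph $f_g(\varphi)$ with $n$ vertices and at most $3n$ edges, where $m\le n\le 540\cdot 5^{4g}m$, such that:
\begin{itemize}
\item $\val(\varphi)=1\implies \avg(f_g(\varphi))\le 6$;
\item $\val(\varphi)\le 1-\delta\implies \avg(f_g(\varphi))\ge \delta g/240$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $g=\max\{3,\lceil\log_5 m\rceil\}$. Then $m\le 5^g\le125m$, so the construction takes polynomial time. Moreover $n\le 540\cdot5^{5g}\le 5^{7g}$, which gives $g\ge(\log n)/17$. The first statement follows with $c=\delta/(17\cdot240)$. Since $n\ge m$, we have $c\log n>6$ except for formulas of bounded size, which can be solved directly.

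An algorithm with ratio $k\log n$, where $k<c/6$, returns a value below $c\log n$ when $\varphi$ is satisfiable. It returns a value at least $c\log n$ when $\val(\varphi)\le1-\delta$. It would therefore solve Gap-3-SAT.
\end{proof}

We need two simple tools to prove Lemma~\ref{lem:main}. The first is a greedy construction in the manner of Erd\H{o}s and Sachs~\cite{ES}.

\begin{lemma}
\label{lem:girth}
Let $g\ge3$ and $h=5^g$. In time polynomial in $h$, one can build a simple connected graph $H$ with $h$ vertices, maximum degree at most $5$, girth at least $g$, and $2h\le|E(H)|\le 5h/2$.
\end{lemma}

\begin{proof}
Start from a path on $h$ vertices. As long as two vertices of degree at most $4$ are at distance at least $g-1$, join them by an edge. This creates no cycle shorter than $g$. At the end, the vertices of degree at most $4$ are pairwise within distance $g-2$. Their number is thus at most $1+5+\dots+5^{g-2}<h/5$. Hence $|E(H)|\ge\frac52\cdot\frac{4h}{5}=2h$. The upper bound follows from the degrees.
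\end{proof}

The second tool describes the spanning trees of a substitution. Let $\Gamma$ be a connected graph with two terminals $s$ and $t$. A \emph{split} of $\Gamma$ is a spanning forest with exactly two trees, one containing $s$ and the other containing $t$. We call these trees the \emph{side of $s$} and the \emph{side of $t$}.

Let $B$ be a simple connected graph whose edges are oriented in some way. We write $B[\Gamma]$ for the graph obtained by replacing each edge $e$ of $B$ with its own copy $\Gamma^e$ of $\Gamma$. The terminals of the copy are identified with the tail and the head of $e$.

\begin{lemma}
\label{lem:subst}
\leavevmode
\begin{enumerate}
\item[(a)] The spanning trees of $B[\Gamma]$ are exactly the subgraphs obtained as follows: choose a spanning tree $\tau$ of $B$, a spanning tree of $\Gamma^e$ for each $e\in\tau$, and a split of $\Gamma^e$ for each $e\notin\tau$. If $B$ has two terminals, the splits of $B[\Gamma]$ are obtained in the same way from the splits $\tau$ of $B$.
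\item[(b)] Let $T$ be a spanning tree of $B[\Gamma]$, with associated tree $\tau$, and let $e\notin\tau$. If $u$ and $v$ lie on different sides of the split of $\Gamma^e$, then $d_T(u,v)\ge d_\tau(e)\,d_\Gamma(s,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each copy meets the rest of the graph only at its terminals. Let $F$ be a spanning tree or a split of $B[\Gamma]$. Every vertex is joined in $F$ to a vertex of $B$. So every component of $F\cap\Gamma^e$ contains a terminal of $\Gamma^e$, and $F\cap\Gamma^e$ is a spanning tree or a split.

Now let $F$ be any union of one spanning tree or split per copy, and let $\tau$ be the set of edges whose copy received a spanning tree. A path of $F$ between two vertices of $B$ crosses a sequence of copies from terminal to terminal, and so does a cycle of $F$. Such a crossing of $\Gamma^e$ exists if and only if $e\in\tau$. Therefore $F$ is acyclic if and only if $\tau$ is, and two vertices of $B$ are joined in $F$ if and only if they are joined in $\tau$. This proves (a).

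For (b), the path of $T$ from $u$ to $v$ goes from $u$ to the terminal of its side, then to the other terminal outside $\Gamma^e$, and then to $v$. The middle part crosses $d_\tau(e)$ copies, and each crossing has length at least $d_\Gamma(s,t)$.
\end{proof}

We prove Lemma~\ref{lem:main} in two steps. We first allow each edge $e$ to have a positive integer weight $w_e$, which counts how many times its stretch is paid. Lengths remain equal to one. We write
\[
\cost(T)=\sum_e w_e\,d_T(e),\qquad w(G)=\sum_{e\in E(G)}w_e .
\]
The second step removes the weights.

\begin{proof}[Proof of Lemma~\ref{lem:main}, step 1: a graph with weights]
Let $H$ and $h=5^g$ be given by Lemma~\ref{lem:girth}, and put
\[
\mu=27h,\qquad U=g\mu hm .
\]
We may assume that every variable occurs in $\varphi$, so there are at most $3m$ variables.

The gadget $\Gamma$ has two terminals $s$ and $t$, one vertex for each variable, and one copy $H_C$ of $H$ for each clause $C$. The \emph{home} of $C$ is $s$ if $C$ is positive, and $t$ if $C$ is negative. There are three kinds of edges. All the paths added below have new interior vertices.
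\begin{itemize}
\item \emph{Clause edges}, of weight $g\mu$. These are the edges of the graphs $H_C$.
\item \emph{Tie edges}, of weight $\mu$. Each vertex of $H_C$ is joined to the home of $C$ by a path of length $g$, called its \emph{tie}.
\item \emph{Light edges}, of weight $1$. Each vertex of $H_C$ is joined by an edge to each variable of $C$. Each variable is joined to $s$ by a path of length $g$, and to $t$ by another path of length $g$.
\end{itemize}
The idea is that $H_C$ has small stretch only if a variable of $C$ serves as its hub. The ties keep $H_C$ on its home side, but they are too long to replace the hub.

The clause edges have total weight between $2U$ and $5U/2$. The tie edges have total weight $U$. The number of light edges is at most $3hm+6gm\le 9hm\le U/2$. Hence
\begin{equation}
\label{eq:weight}
3U\le w(\Gamma)\le 4U .
\end{equation}
Every path from $s$ to $t$ begins with one of the added paths of length $g$ and ends with another. Thus $d_\Gamma(s,t)\ge 2g$.

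We use $H$ a second time, as the host, and set $G=H[\Gamma]$. Then $w(G)=|E(H)|\,w(\Gamma)$.

\medskip
\emph{We first show that $\val(\varphi)=1$ implies that some spanning tree has cost at most $3w(G)$.}
Fix a satisfying assignment, and for each clause $C$ choose a variable $x_C$ that satisfies it. Let $F\subseteq\Gamma$ consist of the following edges:
\begin{itemize}
\item for each variable, the whole path to $s$ if it is true, and the whole path to $t$ if it is false;
\item the other path of each variable, except its edge at the variable;
\item all edges between $x_C$ and $H_C$, for each clause $C$;
\item each tie, except its edge at $H_C$.
\end{itemize}
Then $F$ is a split, and every vertex is within distance $g+1$ in $F$ of the terminal of its side. The variable $x_C$ lies on the home side of $C$, and so do all vertices of $H_C$.

Adding the missing edge on a path of one variable turns $F$ into a spanning tree $F^+$ of $\Gamma$, in which $s$ and $t$ are at distance $2g$. Take any spanning tree $\tau$ of $H$. Use $F^+$ in the copies $\Gamma^e$ with $e\in\tau$, and $F$ in the others. By Lemma~\ref{lem:subst}(a), this is a spanning tree $T$ of $G$. Its diameter is at most $2(g+1)+2g(h-1)\le 3gh$.

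We bound the cost of one copy.
\begin{itemize}
\item Each clause edge has stretch $2$, through $x_C$. These edges cost at most $5U$.
\item A tie has $g-1$ edges of stretch $1$. The ends of its last edge lie on the same side, at depths $g-1$ and $g+1$, so this edge has stretch at most $2g$. The $hm$ ties cost at most $3g\mu hm=3U$.
\item The light edges cost at most $9hm\cdot3gh=U$.
\end{itemize}
The total is at most $9U$, which is at most $3w(\Gamma)$ by~\eqref{eq:weight}. Hence $\cost(T)\le3w(G)$.

\medskip
\emph{We now show that $\val(\varphi)\le1-\delta$ implies that every spanning tree has cost at least $\delta g\,w(G)/80$.}
Let $T$ be a spanning tree of $G$, and let $\tau$ be the associated spanning tree of $H$. Since $|E(H)|\ge 2h$, at least half of the edges of $H$ are outside $\tau$. Fix such an edge $e$, and consider the split that $T$ induces on $\Gamma^e$. The girth of $H$ gives $d_\tau(e)\ge g-1$. By Lemma~\ref{lem:subst}(b),
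\begin{equation}
\label{eq:cross}
d_T(u,v)\ge 2g(g-1)\ge g^2
\end{equation}
whenever $u$ and $v$ lie on different sides of this split.

Declare a variable true if its vertex in $\Gamma^e$ is on the side of $s$, and false otherwise. This assignment falsifies at least $\delta m$ clauses. Let $C$ be one of them. Whether $C$ is positive or negative, none of its variables is on its home side. Let $X$ be the set of vertices of $H_C$ that are not on the home side. We distinguish two cases.

Suppose that $|X|\ge h/10$. The tie of a vertex of $X$ has its two ends on different sides, so it contains an edge whose ends are on different sides. The ties are edge-disjoint. By~\eqref{eq:cross}, the ties of $C$ cost at least $\mu g^2h/10$.

Suppose now that $|X|<h/10$. Fewer than $h/2$ edges of $H_C$ meet $X$, and fewer than $h$ edges of $H_C$ belong to $T$. So at least $h/2$ edges $uv$ of $H_C$ are outside $T$ and have both ends on the home side. For such an edge, the path of $T$ from $u$ to $v$ lies in the home side, and therefore avoids the variables of $C$.
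\begin{itemize}
\item If this path uses only edges of $H_C$, it closes a cycle of $H_C$ with $uv$. Its length is then at least $g-1$.
\item Otherwise it leaves $H_C$ along a tie. The interior vertices of the tie have degree two, so the path contains the whole tie. Its length is then at least $g$.
\end{itemize}
Thus the clause edges of $C$ cost at least $\frac h2\cdot g\mu\cdot(g-1)\ge\mu g^2h/4$.

In both cases, the ties and clause edges of $C$ in $\Gamma^e$ cost at least $\mu g^2h/10$. These edge sets are disjoint for different pairs $(e,C)$. Using~\eqref{eq:weight}, we get
\[
\cost(T)\ \ge\ \frac{|E(H)|}{2}\cdot\delta m\cdot\frac{\mu g^2h}{10}
\ =\ \frac{\delta g}{20}\,U\,|E(H)|
\ \ge\ \frac{\delta g}{80}\,w(G). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}, step 2: removing the weights]
For each edge $e=uv$ of $G$, keep $e$ and add $w_e$ new vertices, each adjacent to $u$ and $v$ only. Let $G'=f_g(\varphi)$ be the resulting simple unweighted graph. Since $G$ is connected and has a cycle, $|V(G)|\le|E(G)|\le w(G)$. Therefore
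\[
w(G)\le n\le 2w(G),\qquad 2w(G)\le|E(G')|\le3w(G).
\]
In particular $|E(G')|\le 3n$. We also have $m\le w(G)\le\frac{5h}{2}\cdot4U=270gh^3m\le270h^4m$, which gives the bounds on $n$.

Let $T$ be a spanning tree of $G$. For each edge $e=uv$, attach the new vertices of $e$ to $u$. This gives a spanning tree $T'$ of $G'$ with
\[
\str(T')=\sum_{e\in E(G)}\Bigl(d_T(e)+w_e\bigl(2+d_T(e)\bigr)\Bigr)\le4\cost(T).
\]
If $\val(\varphi)=1$, step 1 thus gives a tree with $\str(T')\le12w(G)\le6|E(G')|$.

Conversely, let $T'$ be a spanning tree of $G'$. Delete the new vertices that are leaves of $T'$. Each remaining new vertex is the middle of a path of $T'$ between the ends of an edge of $G$; replace that path by the edge. No parallel edges arise, because $T'$ is acyclic. We obtain a spanning tree $T$ of $G$ with $d_T\le d_{T'}$ on $V(G)$. Each of the $w_e$ new vertices $z$ of an edge $e=uv$ satisfies
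\[
d_{T'}(u,z)+d_{T'}(z,v)\ge d_{T'}(u,v)\ge d_T(e).
\]
Hence $\str(T')\ge\cost(T)$. If $\val(\varphi)\le1-\delta$, step 1 gives $\str(T')\ge\delta g\,w(G)/80\ge\delta g\,|E(G')|/240$.
\end{proof}

\section{An $\Omega(\log n)$ lower bound for subexponential time}
\label{sec:eth}

For a given $g$, the size of $f_g(\varphi)$ is linear in $m$. This lets us extend the lower bound far beyond polynomial time. We use the following form of ETH, which incorporates the sparsification lemma.

\begin{conjecture}[Exponential Time Hypothesis~\cite{IPZ}]
\label{conj:eth}
3-SAT on formulas with $m_0$ clauses cannot be solved in time $2^{o(m_0)}$.
\end{conjecture}

\begin{theorem}
\label{thm:eth}
Assume Conjecture~\ref{conj:eth}. For every $0<\varepsilon<1$, there is a constant $k_\varepsilon>0$ such that no algorithm running in time $O(2^{n^{1-\varepsilon}})$ approximates the minimum average stretch of simple unweighted graphs within $k_\varepsilon\log n$.
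\end{theorem}

\begin{proof}
The quasi-linear PCP theorem~\cite{Din} gives a polynomial-time reduction from 3-SAT with $m_0$ clauses to Gap-3-SAT with at most $m_0(\log m_0)^{O(1)}$ clauses, for some constant $\rho<1$. Making the formula monotone at most doubles its size. Let $\varphi$ be the result, with $m$ clauses and gap $\delta$. We may assume that $m$ is larger than any given constant.

Apply Lemma~\ref{lem:main} with $g=\lfloor\frac\varepsilon4\log_5 m\rfloor$. The graph is built in polynomial time and has $n\le540m^{1+\varepsilon}$ vertices, so $g=\Omega(\varepsilon\log n)$. For a small enough constant $k_\varepsilon$, we have $6k_\varepsilon\log n<\delta g/240$. An approximation within $k_\varepsilon\log n$ then separates the two cases of the lemma. Since $n^{1-\varepsilon}=O(m^{1-\varepsilon^2})=o(m_0)$, it would solve 3-SAT in time $2^{o(m_0)}$.
\end{proof}

\section{From average stretch to cycle bases and communication cost}
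\label{sec:other}

The gap in Theorem~\ref{thm:main} is large enough to absorb the differences between the three objectives.

\begin{theorem}
\label{thm:other}
There is a constant $k>0$ such that minimum fundamental cycle basis and optimum communication spanning tree are NP-hard to approximate within $k\log n$, even on simple graphs with unit lengths.
\end{theorem}

\begin{proof}
Give requirement $1$ to adjacent pairs and $0$ to the other pairs. The communication cost of $T$ is then $\str(T)$, and Theorem~\ref{thm:main} applies directly.

The total length of the fundamental cycles of $T$ is
\begin{equation}
\label{eq:cycles}
\sum_{e\notin T}\bigl(d_T(e)+1\bigr)=\str(T)+|E(G)|-2(n-1).
\end{equation}
Since $n-1\le|E(G)|$, this differs from $\str(T)$ by at most $|E(G)|$. In the two cases of Theorem~\ref{thm:main}, the optimum is respectively at most $7|E(G)|$ and at least $(c\log n-1)|E(G)|$.
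\end{proof}

The matching upper bound comes from the following recent result, which is used only in Corollary~\ref{cor:tight}.

\begin{theorem}[\cite{Haj}]
\label{thm:haj}
For every connected $n$-vertex graph $G$ with positive edge lengths, one can construct in polynomial time a distribution over its spanning trees such that $\mathbb{E}[d_T(u,v)]\le O(\log n)\,d_G(u,v)$ for all vertices $u$ and $v$.
\end{theorem}

\begin{corollary}
\label{cor:tight}
Unless $NP\subseteq BPP$, the best ratio achievable in randomized polynomial time is $\Theta(\log n)$ for minimum average stretch, for minimum fundamental cycle basis, and for optimum communication spanning tree.
\end{corollary}

\begin{proof}
The lower bounds follow from the reductions of Theorems~\ref{thm:main} and~\ref{thm:other}. A tree drawn as in Theorem~\ref{thm:haj} has expected communication cost $O(\log n)\sum r_{uv}d_G(u,v)$, and the sum is a lower bound on the optimum. This covers average stretch as well.

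For cycle bases, delete the bridges and treat each component separately. In a bridgeless graph every edge lies on a fundamental cycle, so the optimum is at least the number of edges. We conclude with~\eqref{eq:cycles}.
\end{proof}

\section{Restriction to planar networks of treewidth three}
\label{sec:planar}

The graphs of Section~\ref{sec:main} are far from planar, so one may hope for better algorithms on networks with a simple topology. For communication trees, we show that planarity and bounded treewidth do not help, even together. Here the host is built by recursive series-parallel substitution, and each level adds a constant to the gap, as in~\cite{ABL}. The PCP theorem is not needed.

All lengths are one and all requirements are $0$ or $1$. We call the pairs with requirement $1$ the \emph{demands}. Let $\opt$ be the optimal communication cost. Let $\Lambda$ be the sum of $d_G(u,v)$ over all demands $\{u,v\}$, so that $\opt\ge\Lambda$.

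\begin{theorem}
\label{thm:planar}
On planar graphs of treewidth at most three, with unit lengths and $0$--$1$ requirements, it is NP-hard to distinguish between $\opt=\Lambda$ and $\opt\ge\frac{1}{16}\Lambda\log n$.
\end{theorem}

\begin{lemma}
\label{lem:planar}
Let $\varphi$ be a 3-SAT formula with $r$ variables and $m$ clauses, let $L=3r+15m$, and let $\gamma\ge0$ be an integer. In time polynomial in $L$ and $4^\gamma$, one can build a planar graph $G_\gamma$ of treewidth at most three, with at most $2L\cdot4^\gamma$ vertices, and a set of demands, such that:
\begin{itemize}
\item $\val(\varphi)=1\implies\opt=\Lambda$;
\item $\val(\varphi)<1\implies\opt\ge\gamma\Lambda/4$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Take $\gamma=\lceil\log L\rceil$. The construction is polynomial, and $n\le2\cdot8^\gamma\le16^\gamma$. Hence $\gamma/4\ge(\log n)/16$.
\end{proof}

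\begin{proof}[Proof of Lemma~\ref{lem:planar}, the gadget $G_0$]
By repeating literals, we may assume that clause $j$ is $l_{j,1}\vee l_{j,2}\vee l_{j,3}$. The graph $G_0$ has terminals $s$ and $t$, and a vertex $s'$ joined to $s$ by a path of length $L$.

A \emph{cell} $(y,z,y')$ is a path on three new vertices, whose ends $y$ and $y'$ are both adjacent to $s'$ and to $t$. In any split, the middle vertex $z$ is on the same side as at least one of $y$ and $y'$, since it has no other neighbors. We add the following cells and demands:
\begin{itemize}
\item the demand $\{s,s'\}$;
\item for each variable $x_i$, a cell $(x_i,a_i,\lnot x_i)$, whose ends represent the two literals, and the demand $\{a_i,t\}$;
\item for each clause $j$, two cells $(p_{j,1},b_j,p_{j,2})$ and $(q_j,c_j,p_{j,3})$, the demands $\{q_j,b_j\}$ and $\{c_j,s'\}$, and the three demands $\{p_{j,k},l_{j,k}\}$ for $k=1,2,3$.
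\end{itemize}
The graph has $L+2+3r+6m\le2L$ vertices, and $d_{G_0}(s,t)=L+2$. The demand $\{s,s'\}$ is at distance $L$, each demand $\{q_j,b_j\}$ is at distance $3$, and all other demands are at distance $2$. These distances add up to $L+2r+11m\le2L$.

\medskip
\emph{If $\varphi$ is satisfiable, some split $F$ contains a shortest path for every demand.}
Fix a satisfying assignment, and put the whole path from $s$ to $s'$ in $F$. We first attach the ends of the cells.
\begin{itemize}
\item A literal vertex is attached to $s'$ if the literal is true, and to $t$ otherwise.
\item The vertex $p_{j,k}$ is attached in the same way as $l_{j,k}$.
\item The vertex $q_j$ is attached to $s'$ if $l_{j,1}\vee l_{j,2}$ is true, and to $t$ otherwise.
\end{itemize}
Next, attach $a_i$ to the false literal of $x_i$. Attach $b_j$ to one of $p_{j,1},p_{j,2}$ that is on the same side as $q_j$; one exists by the choice made for $q_j$. Attach $c_j$ to one of $q_j,p_{j,3}$ that is on the side of $s$; one exists because clause $j$ is satisfied. The result is a split, and it realizes the distances listed above.

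\medskip
\emph{If $\varphi$ is not satisfiable, every split separates some demand.}
Suppose that a split separates no demand. Then $a_i$ is on the side of $t$, so at most one of $x_i$ and $\lnot x_i$ is on the side of $s$. Hence some assignment makes true all the literals on the side of $s$.

For each clause $j$, the vertices $s'$ and $c_j$ are on the side of $s$. So $q_j$ or $p_{j,3}$ is on that side. If $q_j$ is, then so is $b_j$, and so is one of $p_{j,1},p_{j,2}$. In all cases some $p_{j,k}$ is on the side of $s$, and so is $l_{j,k}$. The assignment thus satisfies $\varphi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:planar}, the recursion]
Let $D$ be a cycle of length four, with two opposite vertices $s$ and $t$ as terminals and with edges oriented from $s$ towards $t$. For $\gamma\ge1$, let $G_\gamma=D[G_{\gamma-1}]$, and keep the demands of the four copies. Thus $G_\gamma$ consists of $4^\gamma$ copies of $G_0$. Each demand contains a non-terminal vertex of its copy, so all demands are distinct.

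Consider the two-terminal graphs that are planar and have treewidth at most three once an edge is added between their terminals. This class contains a single edge. It contains a cell together with $s'$ and $t$, since adding the edge $s't$ gives a subdivision of $K_4$. It is closed under series and parallel composition, because gluing two graphs along an edge preserves both planarity and the bound on treewidth. Hence it contains $G_\gamma$.

A path that leaves a copy of $G_0$ and returns to it must cross another copy, so its length exceeds $L$. The demands therefore have the same distances in $G_\gamma$ as in $G_0$, and
\begin{equation}
\label{eq:lambda}
\Lambda\le2L\cdot4^\gamma .
\end{equation}

Assume that $\varphi$ is satisfiable. The split $F$ extends to a spanning tree of $G_0$. By induction and Lemma~\ref{lem:subst}(a), the graph $G_\gamma$ has both a spanning tree and a split that contain $F$ in every copy of $G_0$. Hence $\opt=\Lambda$.

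Assume now that $\varphi$ is not satisfiable. If $S$ is a spanning tree or a split of $G_\gamma$, let $I(S)$ be the sum of $d_S(u,v)$ over the demands $\{u,v\}$ that $S$ does not separate. We prove the following by induction on $\gamma$:
\begin{enumerate}
\item[(i)] $d_{G_\gamma}(s,t)\ge2^\gamma L$;
\item[(ii)] every split separates at least $2^\gamma$ demands;
\item[(iii)] $I(S)\ge\frac\gamma2\,4^\gamma L$ for every spanning tree $S$;
\item[(iv)] $I(S)\ge\bigl(\frac\gamma2-1\bigr)4^\gamma L$ for every split $S$.
\end{enumerate}
For $\gamma=0$, we proved (i) and (ii) above, while (iii) and (iv) are trivial. Let $\gamma\ge1$, and put $A=4^{\gamma-1}L$ and $\alpha=(\gamma-1)/2$. Statement (i) holds because a path from $s$ to $t$ crosses two copies of $G_{\gamma-1}$.

Let $S$ be a split. By Lemma~\ref{lem:subst}(a), it induces a split on exactly one copy along each of the two branches of $D$, and spanning trees on the other two copies. The terminals of a split copy lie on different sides of $S$. So every demand separated inside that copy is separated by $S$, which gives (ii). Adding up the demands that are not separated inside their copies, we get
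\[
I(S)\ge2\alpha A+2(\alpha-1)A=(2\gamma-4)A,
\]
which is (iv).

Let $S$ be a spanning tree. It induces spanning trees on three copies and a split on the fourth. This split separates at least $2^{\gamma-1}$ demands. By Lemma~\ref{lem:subst}(b) and (i), each of them is at distance at least $3\cdot2^{\gamma-1}L$ in $S$. These demands contribute at least $3A$, and they are not counted in the value of $I$ for that copy. Hence
\[
I(S)\ge3\alpha A+(\alpha-1)A+3A=2\gamma A,
\]
which is (iii).

Finally, (iii) and~\eqref{eq:lambda} give $\opt\ge\frac\gamma2\,4^\gamma L\ge\gamma\Lambda/4$.
\end{proof}

The demands in Theorem~\ref{thm:planar} are not edges of the network. We leave open whether the minimum average stretch of a planar graph can be approximated within a constant.

\end{document}
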